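\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newenvironment{named}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}

\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}

\title[The Thurston Norm in Polynomial Time]{Hyperbolic Structures and the Thurston Norm in Polynomial Time}
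\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Normal and spun-normal surface theory compute the Thurston norm by searching through a set of surfaces that can be exponentially large. We prove that for a hyperbolic 3-manifold, closed or cusped, no such search is needed once the hyperbolic structure is known. From any triangulation and its holonomy matrices, the norm of a class can be approximated within a factor $1+\eps$ in time polynomial in the input and $1/\eps$. It can be computed exactly in time polynomial in the input and the value of the norm. For a geometric ideal triangulation, the gluing data and a lower bound on the angles suffice. In particular, the genus of a hyperbolic knot can be computed in polynomial time from a diagram and the hyperbolic structure.
\end{abstract}
\maketitle

\section{Introduction}

The Thurston norm $x$ measures the least complexity of an embedded surface in a given homology class of a 3-manifold \cite{ThurstonNorm}. It includes the genus of a knot as a special case, and its unit ball organizes the fibrations of the manifold over the circle. Computing it is one of the main uses of normal surface theory. Algorithms were given by Tollefson and Wang \cite{TW} and by Cooper and Tillmann \cite{CT}, and for ideal triangulations by Cooper, Tillmann, and Worden \cite{CTW}, who use spun-normal surfaces. Fibers need separate treatment in the ideal setting, because Walsh's normalization theorem \cite{Walsh} excludes them. Bryant \cite{Bryant} showed that a once-punctured fiber becomes spun-normal after a change of triangulation. All of these methods search through vertex solutions of the matching equations, and there can be exponentially many of those \cite{Burton}.

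The basic question is whether an exponential search can be avoided. Agol, Hass, and Thurston \cite{AHT} proved that bounding the genus of a knot in an arbitrary 3-manifold is NP-complete, but there the homology class of the spanning surface is not prescribed. For a prescribed class, Lackenby \cite{Lackenby} proved that the value of the Thurston norm has a certificate which can be checked in polynomial time, and Baroni \cite{Baroni} has proved that fibering has one too. Dunfield and Hirani \cite{DH} conjectured that knot genus can be computed in polynomial time when the ambient manifold has second Betti number zero. They proved the analogous statement for least area by linear programming. For hyperbolic manifolds, geometry gives estimates: least area determines the norm up to a factor of $2$ in the closed case \cite{BD}, and the Alexander polynomial twisted by the holonomy gives a lower bound \cite{DFJ}. To our knowledge, no polynomial-time algorithm for the genus was known even with the hyperbolic structure in hand. This paper gives one.

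Section~\ref{sec:prelim} fixes the form of the input: a triangulation with $n$ tetrahedra, together with holonomy matrices whose entries are bounded by $2^b$. We call this \emph{holonomy of size $b$}. The section also recalls Gabai's theorem that the Thurston norm is half the Gromov norm. This expresses the norm as a linear program with infinitely many variables.

Section~\ref{sec:tech} cuts that program down to polynomial size. In Subsection~\ref{sec:smear} we use Thurston's smearing construction \cite{ThurstonNotes} to show that triangles of diameter $R$ achieve the Gromov norm up to a relative error $O(e^{-R/2})$. An error $\eps$ therefore requires only $R=O(\log(1/\eps))$, and a hyperbolic ball of that radius has volume polynomial in $1/\eps$. In Subsections~\ref{sec:fine} and~\ref{sec:fold} we find all the triangles that are needed, starting from an arbitrary triangulation. The procedure is modelled on Stallings' folding of graphs \cite{Stallings}. A degree argument shows that it misses nothing, and it requires no lower bound on the injectivity radius.

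Section~\ref{sec:algo} contains the main theorems.

\begin{named}{Theorem~\ref{main1}}
Let $M$ be a compact oriented 3-manifold whose interior is hyperbolic of finite volume, given by a triangulation with $n$ tetrahedra and holonomy of size $b$. Let $\phi\in H_2(M,\partial M;\ZZ)$ be given by a cycle with $k$-bit coefficients. There are deterministic algorithms which compute
\begin{enumerate}
\item a rational number between $x(\phi)$ and $(1+\eps)x(\phi)$, in time polynomial in $n$, $b$, $k$ and $1/\eps$;
\item the integer $x(\phi)$, in time polynomial in $n$, $b$, $k$ and $x(\phi)$.
\end{enumerate}
\end{named}

For geometric ideal triangulations, which are the usual way to present a cusped manifold, no matrices need to be supplied. (Ge \cite{Ge} has announced that every cusped hyperbolic 3-manifold has such a triangulation. We do not use this.)

\begin{named}{Theorem~\ref{main2}}
Let $\cT^*$ be a geometric ideal triangulation with $n$ tetrahedra, all of whose dihedral angles are at least $2^{-b}$. Then both conclusions of Theorem~\ref{main1} hold when $M$ is given only by the face gluings of $\cT^*$ and the number $b$.
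\end{named}

\begin{named}{Corollary~\ref{cor:genus}}
The genus of a hyperbolic knot in $S^3$, with exterior given as in Theorem~\ref{main1} or~\ref{main2}, can be computed in time polynomial in $n$, $b$ and the crossing number.
\end{named}

Corollary~\ref{cor:ball} computes the whole unit ball when the first Betti number is fixed. Fibered classes are treated like all others throughout. Linear programming has been used for Gromov norms before, notably by Calegari \cite{Calegari} for stable commutator length in free groups.

Section~\ref{sec:examples} gives examples and states as questions what we do not prove. The hyperbolic structure is part of our input, so the conjecture of Dunfield and Hirani is not settled here. The algorithm does not produce an embedded surface or decide fibering. The degrees of the polynomials are large, and the algorithm has not been implemented.

\section{Triangulations, Holonomy, and Norms}\label{sec:prelim}

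Throughout, $M$ is a compact, connected, oriented 3-manifold whose boundary is empty or a union of tori. Its interior is identified with a complete hyperbolic manifold $N=\HH^3/\Gamma$ of finite volume. We use the upper half-space model, with base point $o$ at height $1$ above $0$. Triangulations may have self-identifications. Unless they are called ideal, they triangulate the compact manifold $M$.

\begin{definition}
Let $\cT$ be a triangulation of $M$ with a chosen maximal tree in its 1-skeleton. Each oriented edge then determines an element of $\Gamma<\mathrm{PSL}_2(\CC)$. These matrices are \emph{holonomy of size $b$} for $\cT$, where $b\ge1$, if all their entries have absolute value at most $2^b$.
\end{definition}

These matrices generate $\Gamma$ and move $o$ by $O(b)$. Our algorithms read only polynomially many binary digits of each entry. Those digits may be part of the input or may be supplied by a subroutine, for instance from exact algebraic entries.

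\subsection{Thin Parts}

Fix $\mu=1/10$, which is less than the Margulis constant \cite{Meyerhoff}. Let
\[
\widetilde A=\{y\in\HH^3 : d(y,gy)<\mu \text{ for some } g\in\Gamma\setminus\{1\}\}.
\]
Each component of $\widetilde A$ is either a horoball with parabolic stabilizer $\ZZ^2$, or a tube about a geodesic with loxodromic stabilizer $\ZZ$. Let $A$ be the closure of $\widetilde A/\Gamma$ in $N$. It is a finite disjoint union of cusp neighborhoods and solid tori.

For $s\geq1$ fix an integer $Q(s)=O(e^{4s})$ such that a closed ball of radius $2s$ in $\HH^3$ is covered by $Q(s)$ sets of diameter less than $\mu$.

\begin{lemma}\label{lem:crowd}
Let $p\in\HH^3$ and $s\geq 1$.
\begin{enumerate}
\item If more than $Q(s)$ elements of $\Gamma$ move $p$ by at most $s$, then the closed ball of radius $s$ about $p$ lies in $\widetilde A$.
\item If $\Gamma$ is generated by elements that move $p$ by at most $s$, then every nontrivial element moves $p$ by more than $s/Q(s)$.
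\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $d(y,p)\le s$. Each of the given elements $g$ satisfies $d(gy,p)\le 2s$. So two of them, $g\ne g'$, satisfy $d(gy,g'y)<\mu$, and hence $y\in\widetilde A$.

(2) Suppose $g\neq1$ moves $p$ by at most $s/Q(s)$. Applying (1) to $1,g,\dots,g^{Q(s)}$ puts the ball of radius $s$ about $p$ in one component of $\widetilde A$. Every generator preserves this component, so $\Gamma$ is abelian. This is a contradiction.
\end{proof}

\subsection{The Thurston Norm and the Gromov Norm}

For a compact oriented surface $S$, let $\chi_-(S)$ be the sum of $-\chi$ over the components with $\chi<0$. For $\phi\in H_2(M,\partial M;\ZZ)$, the Thurston norm $x(\phi)$ is the minimum of $\chi_-(S)$ over properly embedded surfaces representing $\phi$. Since $M$ is hyperbolic, $x$ extends to a norm on real homology, and the dual unit ball is a polytope with integral vertices \cite{ThurstonNorm}.

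The \emph{Gromov norm} $\|\cdot\|_1$ on the real homology of a pair $(X,Y)$ is the infimum of the $\ell^1$-norms of representing relative singular cycles, where simplices lying in $Y$ are not counted. We use two published theorems about it.

\begin{theorem}[{Gabai \cite[Corollary 6.18]{Gabai}}]\label{thm:gabai}
For a compact oriented 3-manifold $M$ and $\phi\in H_2(M,\partial M)$, we have $\|\phi\|_1=2x(\phi)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2]{BBFIPP}}]\label{thm:amenable}
Let $(X,Y)$ be a pair of countable CW-complexes such that each component of $Y$ has amenable fundamental group. Then the map $H^j_b(X,Y)\to H^j_b(X)$ in bounded cohomology is an isometric isomorphism for $j\ge2$.
\end{theorem}

For any union $B$ of horoball neighborhoods of all the cusps, we identify $H_2(M,\partial M)$ with $H_2(N,B)$.

\begin{lemma}\label{lem:thinfree}
The image of $\phi\in H_2(M,\partial M)$ in $H_2(N,A)$ has Gromov norm $2x(\phi)$.
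\end{lemma}

\begin{proof}
Let $A_0$ be the union of the cusp components of $A$. By Theorem~\ref{thm:amenable}, applied to both pairs, $H^2_b(N,A)\to H^2_b(N,A_0)$ is an isometric isomorphism. By the Hahn--Banach theorem, the Gromov norm of a class is the supremum of its pairings with bounded classes of norm at most $1$. Hence $H_2(N,A_0)\to H_2(N,A)$ preserves the Gromov norm. Now apply Theorem~\ref{thm:gabai}.
\end{proof}

\subsection{Straight Chains}

Let $X$ be a set with a free action of $\Gamma$ and an equivariant map to $\HH^3$, called \emph{position}. Distances in $X$ are distances between positions. Let $C_j(X)$ be the real vector space generated by tuples $[y_0,\dots,y_j]$ of elements of $X$, where translating by $\Gamma$ leaves a tuple unchanged and permuting it multiplies it by the sign. Since $\Gamma$ is torsion-free, $C_j(X)$ has a basis indexed by the orbits of $(j+1)$-element subsets. We write $\|z\|$ for the $\ell^1$-norm in this basis. A chain is \emph{$\rho$-small} if each of its tuples has diameter at most $\rho$.

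A tuple spans a geodesic simplex, which has the same diameter as the tuple. Averaging over the orderings with signs gives a chain map $\str$ from $C_*(X)$ to the singular chains of $N$, and $\str$ does not increase norms. In the other direction, taking the vertices of a lift gives a chain map $v$ from singular chains to $C_*(\HH^3)$, with $v\circ\str=\mathrm{id}$.

Let $\cH\subset\widetilde A$ be a $\Gamma$-invariant union of open horoballs, one at each parabolic fixed point, and let $B=\cH/\Gamma$. Both are empty if $M$ is closed. A chain in $C_*(\HH^3)$ is \emph{peripheral} if each of its tuples lies in a single horoball of $\cH$. It is a \emph{relative cycle} if its boundary is peripheral. Horoballs are convex, so the usual straightening homotopy \cite[Section 6.1]{ThurstonNotes} shows that $\str$ and $v$ identify the homology of $C_*(\HH^3)$ modulo peripheral chains with $H_*(N,B)$.

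\begin{lemma}\label{lem:small}
If $z,z'\in C_2(\HH^3)$ are $\rho$-small relative cycles in the same class, then $z-z'=\partial w+h$ with $w$ $\rho$-small and $h$ peripheral.
\end{lemma}

\begin{proof}
Let $u=\str(z-z')$, and write $u=\partial W$ modulo singular chains in $B$. Let $\mathrm{sd}$ be a power of barycentric subdivision for which the simplices of $\mathrm{sd}\,W$ have lifts of diameter at most $\rho$. Let $T$ be the standard chain homotopy with $\mathrm{id}-\mathrm{sd}=\partial T+T\partial$. Each simplex of $T\tau$ lies in the image of $\tau$. Hence $u=\partial(\mathrm{sd}\,W+Tu)$ modulo chains in $B$, and we take $w=v(\mathrm{sd}\,W+Tu)$.
\end{proof}

\section{Smearing and Folding}\label{sec:tech}

\subsection{Smearing Norm-Minimizing Surfaces}\label{sec:smear}

We need the following standard fact about pleated surfaces; see \cite[Chapter 8]{ThurstonNotes} and \cite[Chapter 5]{CEG}. Let $F\subset M$ be a connected, oriented, incompressible, $\partial$-incompressible surface with $\chi(F)<0$. Then the interior of $F$ has a complete hyperbolic metric of finite area for which the inclusion is properly homotopic to a 1-Lipschitz map into $N$. The map is obtained by straightening an ideal triangulation of $F$. When $F$ is closed, the triangulation is spun about a simple closed curve with loxodromic holonomy.

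\begin{proposition}\label{prop:smear}
Let $R\ge3$. Every $\phi\in H_2(M,\partial M;\ZZ)$ is represented by an $(R+2)$-small relative cycle $z\in C_2(\HH^3)$ with
\[
\|z\|\le \frac{2x(\phi)}{1-3e^{-R/2}}.
\]
\end{proposition}

\begin{proof}
Take a norm-minimizing surface. Its components with $\chi\geq0$ are null-homologous, and we discard them. The others are incompressible and $\partial$-incompressible, and it suffices to treat one of them. Write its interior as $F=\HH^2/\Gamma_F$, and let $f\colon F\to N$ be a 1-Lipschitz map as above.

Let $\Delta=(v_0,v_1,v_2)$ be a positively oriented equilateral triangle in $\HH^2$ with side $R$. Its angle $\theta$ satisfies $\sin(\theta/2)=1/(2\cosh(R/2))\le e^{-R/2}$. So $\theta\le\pi e^{-R/2}$, and
\[
\area(\Delta)=\pi-3\theta\ge\pi(1-3e^{-R/2}).
\]
Give $G=\mathrm{PSL}_2(\mathbb R)$ the Haar measure which projects to area on $\HH^2$. It is invariant on both sides. Choose a $\Gamma_F$-equivariant Borel map $\sigma\colon\HH^2\to\HH^2$ which has locally finite image and moves points by at most $1$. Put
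\[
u=\frac1{\area(\Delta)}\int_{\Gamma_F\backslash G}[\sigma(gv_0),\sigma(gv_1),\sigma(gv_2)]\,dg .
\]
This is a locally finite alternating chain on $F$. It is $(R+2)$-small, and
\[
\|u\|\le\frac{\area(F)}{\area(\Delta)}\le \frac{2|\chi(F)|}{1-3e^{-R/2}}.
\]

A half-turn in $G$ interchanges $v_i$ and $v_j$. By right invariance, every bounded, Borel, antisymmetric, $\Gamma_F$-invariant function $\beta$ on pairs of points satisfies
\begin{equation}\label{eq:halfturn}
\int_{\Gamma_F\backslash G}\beta(gv_i,gv_j)\,dg=0 .
\end{equation}
Taking for $\beta(y,y')$ the coefficient of a given edge in $[\sigma y,\sigma y']$ shows that $\partial u=0$.

To identify the class of $u$, let $\omega$ be a compactly supported 2-form on $F$, and lift it to $\HH^2$. Let $\beta(y,y')$ be its integral over a chain bounded by the closed geodesic polygon $y,\sigma y,\sigma y',y'$. Applying $\sigma$ to the vertices of a geodesic triangle $(y_0,y_1,y_2)$ changes the integral of $\omega$ over it by $\beta(y_0,y_1)+\beta(y_1,y_2)+\beta(y_2,y_0)$. By \eqref{eq:halfturn} and Fubini's theorem,
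\[
\int_u\omega=\frac1{\area(\Delta)}\int_{\Gamma_F\backslash G}\Big(\int_{g\Delta}\omega\Big)dg=\int_F\omega .
\]
So $u$ is a locally finite fundamental cycle of $F$.

Choose horoball neighborhoods $U$ of the cusps of $F$ with $f(U)\subset B$, and delete the triangles of $u$ that lie in $U$. What remains is a finite fundamental cycle of $(F,U)$. Apply the lift of $f$ to its vertices. The result represents $f_*[F]$, and neither its norm nor the diameters of its triangles have increased.
\end{proof}

\subsection{Fine Triangulations}\label{sec:fine}

From now on $\cT$ has $n$ tetrahedra and holonomy of size $b$. Fix an integer $r\ge8$, called the \emph{scale}, and put
\[
D=2r+2,\qquad Q=Q(2D)=e^{O(r)}.
\]

We first choose the horoballs. On each boundary torus take an essential edge loop with $O(n)$ edges. For each boundary plane $\Pi$ of the universal cover $\widetilde M$, this gives a parabolic element $a_\Pi$ stabilizing $\Pi$. Choose, equivariantly, an open horoball $H_\Pi$ at its fixed point so that
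\begin{equation}\label{eq:horoball}
a_\Pi,\,a_\Pi^2,\dots,a_\Pi^{Q+1}\ \text{ move every point within $2D$ of $H_\Pi$ by less than $\mu$.}
\end{equation}
For a parabolic $a$, the function $\sinh(d(y,ay)/2)$ is multiplied by $e^{-t}$ when $y$ moves a distance $t$ toward the fixed point. So we can take $H_\Pi$ within distance $d(o,a_\Pi o)+O(r)$ of $o$. Let $\cH$ be the union of the $H_\Pi$.

\begin{lemma}\label{lem:fine}
In time polynomial in $n$, $b$ and $r$, one can construct an iterated barycentric subdivision $\cT'$ of $\cT$, and equivariant positions for the vertices of its universal cover, such that:
\begin{enumerate}
\item adjacent vertices are at distance at most $1$;
\item the vertices of each boundary plane $\Pi$ lie in $H_\Pi$;
\item each orbit has a representative within distance $O(nb+r)$ of $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift the maximal tree. Place its interior vertices at $o$. If one of its vertices lies on a plane $\Pi$, then $a_\Pi$ is a product of $O(n)$ of the given matrices, so the vertex can be placed in $H_\Pi$ within $O(nb+r)$ of $o$. Extend equivariantly. All edges now have length at most some $L=O(nb+r)$.

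Subdivide barycentrically. For one cell in each orbit, list its vertices as $y_0,\dots,y_3$, with repetitions if it has fewer than four. Place its barycenter at the midpoint $y$ of the midpoints of $y_0y_1$ and $y_2y_3$. Distance functions are convex, so $d(y,y_j)\le\frac14\sum_i d(y_i,y_j)\le\frac34L$. Hence $y$ is within $\frac34L$ of the whole convex hull of the $y_i$, and all new edges have length at most $\frac34L$. Conditions (2) and (3) persist, because every new vertex lies in the convex hull of the original cell containing it.

After $O(\log L)$ rounds, and at least two, we have a simplicial complex satisfying (1). It has $n\cdot24^{O(\log L)}$ tetrahedra.
\end{proof}

Let $P$ be the set of vertices of the universal cover of $\cT'$, and let $m$ be the number of orbits. Attach a collar $\partial M\times[0,\infty)$ to $M$ to get an open manifold $M^+$. Define $f\colon M^+\to N$ by sending each simplex of $\cT'$ to the geodesic simplex on the positions of its vertices, and each collar line to a geodesic ray into the corresponding cusp.

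The map $f$ may flatten and overlap tetrahedra. However, the straight-line homotopy joins it to a homeomorphism, and this homotopy is proper because horoballs are convex. So $f$ is proper of degree one, and in particular surjective. It sends the collar into $B$. Therefore
\begin{equation}\label{eq:dense}
\text{every point of $\HH^3\setminus\cH$ is within distance $1$ of a vertex in $P$.}
\end{equation}

\subsection{Folding}\label{sec:fold}

Vertices that are close in $\HH^3$ may be far apart in the triangulation. We now find all close pairs outside the very thin part.

We consider $\Gamma$-invariant graphs $E$ with vertex set $P$ which contain the 1-skeleton and whose edges have length at most $D$. Given such a graph, call a vertex \emph{deep} if it lies on $\partial\widetilde M$ or has more than $Q$ neighbors in a single $\Gamma$-orbit. Call it \emph{shallow} otherwise. A shallow vertex has at most $mQ$ neighbors.

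\begin{lemma}\label{lem:deep}
The closed ball of radius $2D$ about a deep vertex lies in $\widetilde A$.
\end{lemma}

\begin{proof}
For boundary vertices this follows from \eqref{eq:horoball}. If $p$ has distinct neighbors $g_0q,\dots,g_Qq$, then each $g_ig_0^{-1}$ moves $p$ by at most $d(p,g_iq)+d(g_0q,p)\le 2D$. Apply Lemma~\ref{lem:crowd}(1).
\end{proof}

Partition $P$ into \emph{clusters}. Each shallow vertex is a cluster by itself. On the deep vertices, take the equivalence relation generated by being adjacent or having a common neighbor. By Lemma~\ref{lem:deep}, a cluster of deep vertices lies in one component of $\widetilde A$, and its stabilizer preserves that component. The \emph{star} of a cluster consists of its vertices and their neighbors.

\begin{definition}
The graph $E$ is \emph{folded} if $p$ and $q$ are adjacent whenever they are distinct vertices in the star of one cluster, $p$ is shallow, and $d(p,q)\le2r$.
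\end{definition}

\begin{proposition}\label{prop:complete}
Let $E$ be folded and let $p$ be shallow. Then $p$ is adjacent to every vertex $q\ne p$ with $d(p,q)<2r$, and $p$ has distance at least $r$ from $\cH$.
\end{proposition}

\begin{proof}
We glue balls together according to $E$ and show that the result is $\HH^3$.

Let $I$ consist of the vertices in $P$ and the boundary planes of $\widetilde M$. For a vertex $q$ let $U_q$ be the open ball of radius $r$ about $q$, and for a plane let $U_\Pi=H_\Pi$. The vertices of $\Pi$ lie in one cluster, and we regard $\Pi$ as a member of that cluster. Write $i\approx j$ if $i,j\in I$ are in the same cluster or are adjacent vertices.

\smallskip
\noindent\textbf{Step 1.} \emph{If $q$ is shallow and lies in the star of the cluster of $\Pi$, then $U_q\cap H_\Pi=\emptyset$.}

The element $a_\Pi$ preserves this star. If $U_q$ met $H_\Pi$, then by \eqref{eq:horoball} the vertices $a_\Pi q,\dots,a_\Pi^{Q+1}q$ would be within $\mu$ of $q$. They would all be neighbors of $q$, since $E$ is folded. This would make $q$ deep.

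\smallskip
\noindent\textbf{Step 2.} \emph{If $i\approx j\approx l$ and $U_i\cap U_j\cap U_l\ne\emptyset$, then $i\approx l$.}

We may assume that the three indices are distinct. Suppose first that neither $i$ nor $l$ is a shallow vertex. If $j$ is shallow, then $i$ and $l$ are deep vertices with a common neighbor. If $j$ is not shallow, then all three indices are in one cluster. In both cases $i\approx l$.

Now suppose that one of the two, say $i$, is shallow. Then $i$ is adjacent to $j$, so it lies in the star of the cluster of $j$. By Step 1, $l$ is not a plane. So $l$ is a vertex in the same star, and $d(i,l)<2r$. Since $E$ is folded, $i\approx l$.

\smallskip
\noindent\textbf{Step 3.} \emph{If $U_i\cap U_j\neq\emptyset$, then $i\approx j$.}

In the disjoint union of the sets $U_i$, identify $y\in U_i$ with $y\in U_j$ whenever $i\approx j$. This is an equivalence relation by Step 2. Let $\widetilde Z$ be the quotient. Each $U_i$ embeds in it as an open set, and there is an equivariant local isometry $\widetilde Z\to\HH^3$. Two distinct points over the same $y$ lie in sets $U_i$ and $U_j$ with $i\not\approx j$, and such sets are disjoint in $\widetilde Z$. So $\widetilde Z$ is Hausdorff, and $Z=\widetilde Z/\Gamma$ is an oriented manifold with a local isometry to $N$.

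The map $f$ lifts to a map $f'\colon M^+\to Z$. Indeed, send each simplex into $U_q$ for any one of its vertices $q$, and send the collar of $\Pi$ into $U_\Pi$. These choices agree, because the vertices of a simplex are adjacent and the vertices of $\Pi$ are in the cluster of $\Pi$. Each $U_i$ is connected and meets the image, so $Z$ is connected. The map $f'$ is proper because $f$ is, so it has a degree.

Let $y\in N$. The fiber of $Z\to N$ over $y$ is discrete, and the compact set $f^{-1}(y)$ is the disjoint union of the sets $f'^{-1}(y')$ for $y'$ in this fiber. By additivity of degree,
\[
1=\deg f=\sum_{y'\mapsto y}\deg f',
\]
where only finitely many terms are nonzero. Hence the fiber is a single point. As $\Gamma$ acts freely on $\HH^3$, the map $\widetilde Z\to\HH^3$ is injective. This proves Step 3.

\smallskip
A shallow vertex is related by $\approx$ only to itself and its neighbors, so both assertions follow from Step 3.
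\end{proof}

It remains to construct a folded graph. For the rest of this section, ``polynomial'' and $\poly$ refer to a polynomial in $n$, $b$ and $e^r$. Call a point \emph{moderate} if its distance from $o$ is at most $\poly$, and call an isometry moderate if it sends $o$ to a moderate point. The following two facts allow exact decisions to be made from approximate matrices.

\begin{enumerate}
\item[(a)] By Lemma~\ref{lem:crowd}(2), nontrivial elements of $\Gamma$ move a moderate point by at least $2^{-\poly}$. So equality of moderate elements of $\Gamma$ can be decided from polynomially many digits.
\item[(b)] Every closed geodesic meets $N\setminus B$. By \eqref{eq:dense} and Lemma~\ref{lem:fine}(3) it has a lift through a moderate point, so its length $\ell$ is at least $2^{-\poly}$. A loxodromic $g$ of length $\ell$ satisfies $|\tr^2g-4|\ge\ell^2$, so it can be told from a parabolic. If its axis is at distance $\rho$ from $o$, then $\sinh(d(o,go)/2)\ge\cosh\rho\,\sinh(\ell/2)$. So the axis of a moderate loxodromic contains a moderate point.
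\end{enumerate}

The next lemma lets us cross a thin part without walking through it.

\begin{lemma}\label{lem:lattice}
Let $\Lambda<\Gamma$ be trivial or preserve a component of $\widetilde A$, and let it be given by polynomially many moderate generators. Let $p$ and $q$ be moderate points. In polynomial time one can list distinct elements $g\in\Lambda$ with $d(p,gq)\le D$, so that the list either has $Q+2$ entries or contains every $g\in\Lambda$ with $d(p,gq)\le2r$.
\end{lemma}

\begin{proof}
If $\Lambda$ is trivial, one approximate distance suffices. Otherwise, using (a) and (b), conjugate by a moderate isometry so that $\Lambda$ consists of maps $g_\lambda(\zeta)=\zeta+\lambda$, or of maps $g_\lambda(\zeta)=e^\lambda\zeta$. The numbers $\lambda$ that occur form a discrete subgroup $\widehat\Lambda<\CC$, which contains $2\pi i$ in the second case. Its generators have absolute value at most $2^{\poly}$, and its nonzero elements have absolute value at least $2^{-\poly}$.

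The area spanned by two generators is therefore zero or at least $2^{-\poly}$. So we can select a maximal independent set of generators. With respect to this set, the other generators have rational coordinates with polynomially many bits. Continued fractions recover these coordinates exactly, and the Hermite normal form then gives a basis of $\widehat\Lambda$ \cite{GLS}.

For a suitable $\lambda_0\in\CC$, write $\lambda-\lambda_0=s+it$. In the parabolic case, if $p$ and $q$ have heights $h$ and $h'$, then
\[
\cosh d(p,g_\lambda q)=\frac{h^2+h'^2}{2hh'}+\frac{s^2}{2hh'}+\frac{t^2}{2hh'}.
\]
In the loxodromic case, if $p$ and $q$ have distances $\rho$ and $\rho'$ from the axis, then
\[
\cosh d(p,g_\lambda q)=\cosh(\rho-\rho')+\cosh\rho\cosh\rho'\,(\cosh s-1)+\sinh\rho\sinh\rho'\,(1-\cos t).
\]
Let $T=\cosh2r$. We can certify either that the first term exceeds $T$, in which case the empty list is correct, or that it is at most $2T$. In the latter case, let $W$ be the rectangle in the $(s,t)$-plane on which each of the other two terms is at most $T$. In the loxodromic case we cut it off at $|t|\le\pi$. Every $g\in\Lambda$ with $d(p,gq)\le2r$ equals $g_\lambda$ for some $\lambda\in\lambda_0+W$. On a $2^{-\poly}$-neighborhood of $W$, all three terms are at most $2T$, so there $\cosh d\le6T<\cosh D$.

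In the coordinates given by the basis of $\widehat\Lambda$, choose a rational parallelogram which contains $\lambda_0+W$ and lies in that neighborhood of it. Its integer points can be listed in lexicographic order, in polynomial time per point, by integer programming in two variables \cite{Lenstra}. Each element of $\Lambda$ occurs at most twice. Stop when $Q+2$ distinct elements have appeared or the points run out.
\end{proof}

\begin{proposition}\label{prop:fold}
A folded graph can be constructed in time polynomial in $n$, $b$ and $e^r$.
\end{proposition}

\begin{proof}
Store a vertex as an element of $\Gamma$ together with one of the $m$ representatives from Lemma~\ref{lem:fine}. Store $E$ as the finite graph $E/\Gamma$, with edges labelled by elements of $\Gamma$. Start with the 1-skeleton and repeat the following step.

Determine the deep vertices. Form the finite labelled graph whose edges are the orbits of pairs of deep vertices that are adjacent or have a common neighbor. Each component of this graph corresponds to an orbit of clusters. A spanning tree of the component gives one cluster $C$ in that orbit, generators of its stabilizer $\Gamma_C$, and polynomially many vertices representing all the $\Gamma_C$-orbits in its star. For a shallow cluster, the stabilizer is trivial and the star is finite. In all cases these vertices, and the images of $o$ under the generators, are within $O(nb+mD)$ of $o$.

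For each such $C$, and each pair $p,q$ of representatives with $p$ shallow, apply Lemma~\ref{lem:lattice} to $\Gamma_C$. Suppose that some listed vertex $gq$ is neither $p$ nor a neighbor of $p$. Then add the orbit of the edge from $p$ to $gq$, and begin the next step. This must happen if a list has $Q+2$ entries, because $p$ is shallow. So if no edge is added, every list is complete and $E$ is folded.

Each step gives a new neighbor to an orbit of shallow vertices, and deep vertices stay deep. There are therefore at most $m(mQ+1)$ steps that add an edge.

Finally we bound the precision needed. Every stored label moves $o$ by $O(nb+r)$. So the bounds used in one step are given by a fixed polynomial that does not depend on the number of earlier steps. The new label is computed from the old ones by polynomially many arithmetic operations, square roots, logarithms and exponentials. By (a) and (b), each of these magnifies errors by at most $2^{\poly}$. Each step thus loses polynomially many digits, and a polynomial working precision suffices for the whole run.
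\end{proof}

\section{The Algorithm}\label{sec:algo}

Fix a scale $r$, and construct $\cT'$ and a folded graph $E$. Subdividing the given cycle produces a chain $c\in C_2(P)$ that represents $\phi$.

Call a 4-element subset of $P$ \emph{admissible} if it consists of a shallow vertex and three of its neighbors. There are at most $m(mQ)^3$ orbits of admissible sets. For $z\in C_2(P)$, let the \emph{cost} $\kappa(z)$ be the sum of the absolute values of its coefficients on triangles whose three vertices are all shallow. Define
\begin{equation}\label{eq:lp}
x_r(\phi)=\tfrac12\min_w\ \kappa(c+\partial w),
\end{equation}
where $w\in C_3(P)$ ranges over real combinations of admissible sets. This is a linear program. Its value may depend on the choices made, but the following estimate does not.

\begin{theorem}\label{thm:sandwich}
For every $r\ge8$,
\[
x(\phi)\ \le\ x_r(\phi)\ \le\ \frac{x(\phi)}{1-3e^{-(r-5)/2}} .
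\]
\end{theorem}

\begin{proof}
For the lower bound, let $w$ be any combination of admissible sets. The chain $\str(c+\partial w)$ represents the image of $\phi$ in $H_2(N,A)$. Every triangle of $c+\partial w$ has diameter at most $2D$. By Lemma~\ref{lem:deep}, a triangle with a deep vertex therefore straightens into $A$. Lemma~\ref{lem:thinfree} now gives $\kappa(c+\partial w)\ge2x(\phi)$.

For the upper bound, let $z$ be the cycle of Proposition~\ref{prop:smear} with $R=r-5$. Let $\bar c\in C_2(\HH^3)$ be obtained from $c$ by replacing vertices with their positions. Both are $(r-3)$-small relative cycles representing $\phi$. By Lemma~\ref{lem:small},
\[
z=\bar c+\partial w_0+h_0,
\]
where $w_0$ is $(r-3)$-small and $h_0$ is peripheral.

Let $X=P\sqcup\cH$. Call the points of $\cH$ deep, and extend $\kappa$ to $C_2(X)$ accordingly. By \eqref{eq:dense} there is an equivariant map $\nu\colon\HH^3\to X$ which is the identity on $\cH$ and sends every other point to a vertex within distance $1$.

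The chain $\nu\bar c$ is obtained from $c$ by moving each vertex a distance at most $1$, and boundary vertices move to points of $\cH$. The prism operator, for the natural vertex order of a barycentric subdivision, gives $\nu\bar c=c+\partial w_1+h_1$. Here $w_1$ is $3$-small. The chain $h_1$ is the prism on $\partial c$, so it has no shallow vertex. Hence
\[
\nu z=c+\partial w_2+h_2,
\]
where $w_2=\nu w_0+w_1$ is $(r-1)$-small and $h_2$ has no shallow vertex.

Let $w$ be the part of $w_2$ supported on tetrahedra that have a shallow vertex. By Proposition~\ref{prop:complete}, the other three vertices of such a tetrahedron lie in $P$ and are neighbors of the shallow one. So $w$ is a combination of admissible sets. The faces of the omitted tetrahedra have cost zero. Therefore
\[
2x_r(\phi)\le\kappa(c+\partial w)=\kappa(\nu z)\le\|z\|,
\]
and Proposition~\ref{prop:smear} completes the proof.
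\end{proof}

\begin{theorem}\label{main1}
Let $M$ be a compact oriented 3-manifold whose interior is hyperbolic of finite volume, given by a triangulation with $n$ tetrahedra and holonomy of size $b$. Let $\phi\in H_2(M,\partial M;\ZZ)$ be given by a cycle with $k$-bit coefficients. There are deterministic algorithms which compute
\begin{enumerate}
\item a rational number between $x(\phi)$ and $(1+\eps)x(\phi)$, in time polynomial in $n$, $b$, $k$ and $1/\eps$;
\item the integer $x(\phi)$, in time polynomial in $n$, $b$, $k$ and $x(\phi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We may assume $\eps\le1$. Choose an integer $r$ between $5+2\ln(6/\eps)$ and $7+2\ln(6/\eps)$, so that $e^r=O(\eps^{-2})$. Theorem~\ref{thm:sandwich} gives
\[
x(\phi)\le x_r(\phi)\le\frac{x(\phi)}{1-\eps/2}\le(1+\eps)x(\phi).
\]
Construct $\cT'$ and $E$ by Lemma~\ref{lem:fine} and Proposition~\ref{prop:fold}. List the admissible sets at each shallow representative, and list their faces. Two ordered tuples are in the same orbit exactly when some element of $\Gamma$ matches their first vertices and this unique element also matches the others. This can be decided by (a). So the program \eqref{eq:lp} can be written down exactly. It has polynomial size and integer coefficients, and it can be solved in polynomial time \cite{GLS}.

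(2) Apply (1) with $\eps=1$ to find an integer $J$ with $x(\phi)<J\le2x(\phi)+1$. Apply it again with $\eps=1/J$. The answer lies in $[x(\phi),x(\phi)+1)$, so its integer part is $x(\phi)$.
\end{proof}

An ideal triangulation is \emph{geometric} if the complete hyperbolic structure is obtained by realizing each tetrahedron as a positively oriented ideal tetrahedron. In this setting, a class is given by an integral combination of faces.

\begin{theorem}\label{main2}
Let $\cT^*$ be a geometric ideal triangulation with $n$ tetrahedra, all of whose dihedral angles are at least $2^{-b}$. Then both conclusions of Theorem~\ref{main1} hold when $M$ is given only by the face gluings of $\cT^*$ and the number $b$.
\end{theorem}

\begin{proof}
We compute the holonomy to any requested precision. By the theorem of Casson and Rivin (see \cite[Theorem 1.2]{FG}), the geometric angles are a critical point of the volume function on the polytope of angle structures. Measure angles in units of $\pi$, and restrict to the rational polytope on which every angle is at least $2^{-b-2}\pi$. The critical point lies in its relative interior.

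For one tetrahedron with angles $\alpha$, $\beta$ and $\gamma=\pi-\alpha-\beta$, the negative of the Hessian of the volume is
\[
\begin{pmatrix}\cot\alpha+\cot\gamma&\cot\gamma\\ \cot\gamma&\cot\beta+\cot\gamma\end{pmatrix}.
\]
It has determinant $1$, positive diagonal entries, and trace at most $2^{b+3}$ on our polytope. So its eigenvalues are at least $2^{-b-3}$. The critical point is therefore the maximum, and a point whose volume is within $\delta$ of the maximum is within $2^{O(b)}\sqrt\delta$ of it. The volume is a sum of values of the Lobachevsky function, which can be evaluated in polynomial time. So the ellipsoid method \cite{GLS} gives $j$ digits of every angle in time polynomial in $n$, $b$ and $j$.

Each shape $\zeta=e^{i\alpha}\sin\beta/\sin\gamma$ satisfies $|\zeta|^{\pm1},|1-\zeta|^{\pm1}\le2^{b+1}$. Developing across one face therefore contributes a matrix with entries of size $2^{O(b)}$. Truncate the tetrahedra and subdivide barycentrically, to get a triangulation of $M$ with $O(n)$ tetrahedra. Each of its edges, closed up through a maximal tree, is homotopic to a loop crossing $O(n^2)$ faces of $\cT^*$. This gives holonomy of size $O(n^2b)$, whose digits can be computed in polynomial time. Now apply Theorem~\ref{main1}.
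\end{proof}

\begin{corollary}\label{cor:genus}
The genus of a hyperbolic knot in $S^3$, with exterior given as in Theorem~\ref{main1} or~\ref{main2}, can be computed in time polynomial in $n$, $b$ and the crossing number.
\end{corollary}

\begin{proof}
Integer linear algebra finds a generator $\phi$ of $H_2(M,\partial M;\ZZ)\cong\ZZ$ in polynomial time. The genus is $(x(\phi)+1)/2$. By Seifert's algorithm, $x(\phi)$ is at most the crossing number.
\end{proof}

\begin{corollary}\label{cor:ball}
Fix $\beta\ge1$. Let $M$ be given as in Theorem~\ref{main1} or~\ref{main2}, with first Betti number $\beta$. Suppose that a basis of $H_2(M,\partial M;\ZZ)$ is given by cycles with $k$-bit coefficients, and that its elements have norm at most $J$. Then the unit ball of the Thurston norm can be computed in time polynomial in $n$, $b$, $k$ and $J$.
\end{corollary}

\begin{proof}
In the dual basis, the dual ball has integral vertices in $[-J,J]^\beta$. By Cramer's rule, each of its facets has an integral normal vector with entries at most $(\beta-1)!\,(2J)^{\beta-1}$ in absolute value. The vertices of the unit ball are multiples of these normals. So the unit ball is the convex hull of the points $\psi/x(\psi)$, where $\psi$ ranges over the nonzero integral vectors obeying this bound. There are polynomially many such $\psi$, and each has polynomially bounded norm.
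\end{proof}

\section{Examples and Questions}\label{sec:examples}

\begin{example}
By Theorem~\ref{thm:sandwich}, the integer part of $x_r(\phi)$ is $x(\phi)$ as soon as
\[
r>5+2\ln(3x(\phi)+3).
\]
This threshold depends only on the norm, and not on the manifold or the triangulation. The fiber of the figure-eight knot is not spun-normal in the standard ideal triangulation \cite{Kang}. It has $x=1$, and scale $9$ suffices. The fiber of the $(-2,3,7)$-pretzel knot is not spun-normal in the triangulation with three tetrahedra, and Bryant \cite{Bryant} enlarges the triangulation to make it so. It has $x=9$, and scale $12$ suffices, starting from the original triangulation.
\end{example}

\begin{example}
Let $M$ be the exterior of a hyperbolic link in $S^3$ which has $\beta$ components and a diagram with $J$ crossings. Suppose that the meridians are marked on $\partial M$, and take the basis dual to them. Each basis element is the average of the classes of two Seifert surfaces, for two orientations of the link that agree on exactly one component. By Seifert's algorithm, each basis element thus has norm at most $J$. So for fixed $\beta$, Corollary~\ref{cor:ball} computes the entire unit ball in time polynomial in $n$, $b$ and the number of crossings. After that, the norm of any class can be evaluated exactly in time polynomial in its bit length.
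\end{example}

\subsection{Questions}

The exact algorithm is polynomial in the value of the norm. For a class of exponentially large norm, Theorem~\ref{main1} gives only an approximation in polynomial time.

\begin{question}
Can $x(\phi)$ be computed exactly in time polynomial in $n$, $b$ and $k$ alone?
\end{question}

An optimal solution of \eqref{eq:lp} is a real singular cycle. Gabai's theorem guarantees an embedded surface that is at least as efficient, but it does not provide a fast way to find one.

\begin{question}
From the same input, can one construct in polynomial time a norm-minimizing normal surface representing $\phi$? Can one decide in polynomial time whether $\phi$ is fibered?
\end{question}

Unlike geometricity, the existence of a strict angle structure can be tested by linear programming. Our proof needs both thin triangles and a fixed bound on volume growth, and we do not know how to extract these from angles alone.

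\begin{question}
Does Theorem~\ref{main2} hold for every ideal triangulation that admits a strict angle structure?
\end{question}

\end{document}
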